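\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title{Poincar\'e extensions of rational maps and uniformly quasiregular Blaschke products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Martin's problem of deciding which rational maps extend to uniformly quasiregular self-maps of the unit ball in $\R^3$. An extension exists if and only if no critical point is recurrent and there is at most one periodic Fatou component. Up to quasiconformal conjugacy, this lists the boundary values of all proper non-injective uniformly quasiregular self-maps of $\B^3$. Necessity comes from a strict form of Fletcher's Schwarz-Pick Lemma, and sufficiency from an explicit construction. As applications, no such self-map has zero hyperbolic step, and Sierpi\'nski carpets occur as Julia sets in every dimension. In dimensions $n\geq 4$, we prove that if a proper non-injective uniformly quasiregular self-map of $\B^n$ has an interior fixed point, then its boundary map is of Latt\`es type.
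\end{abstract}

\maketitle

\section{Introduction}

Every M\"obius transformation of the Riemann sphere $\S^2$ extends to an isometry of the hyperbolic ball $\B^3$. This observation of Poincar\'e brings three-dimensional geometry into the study of Kleinian groups, and one would like a counterpart for the iteration of rational maps. Liouville's Theorem forbids a conformal extension once the degree exceeds one. The closest substitute is an extension which is conformal for some bounded measurable conformal structure or, equivalently by Iwaniec and Martin \cite{IM96}, one which is uniformly quasiregular.

We call a proper, non-injective, uniformly quasiregular self-map of $\B^n$ a {\it Blaschke product}. Such a map extends continuously to the boundary. If $n=3$ and the boundary map is a rational map $R$, we call the Blaschke product a {\it Poincar\'e extension} of $R$. Every Blaschke product of $\B^3$ is quasiconformally conjugate to a Poincar\'e extension. All rational maps in this paper have degree at least two.

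Martin \cite{Mar04} asked which rational maps have a Poincar\'e extension. He produced extensions on the stable component of parameter space where there is a single attracting basin and the Julia set is a Cantor set. He also found obstructions, which show in particular that polynomials never extend. Mayer's power maps \cite{May97} give extensions of Latt\`es maps, and other notions of extension are studied in \cite{CMS15}. On the dynamical side, Fletcher and Macclure \cite{FM20} proved a Denjoy-Wolff Theorem for Blaschke products of $\B^3$. Recently Fletcher \cite{Fle26} proved Schwarz-Pick and Denjoy-Wolff Theorems for all uniformly quasiregular self-maps of $\B^n$.

Our main result is a complete answer to Martin's question. A critical point is {\it recurrent} if it lies in its own $\omega$-limit set, so periodic critical points are recurrent.

\begin{theorem}[Poincar\'e extension]
\label{thm:main}
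A rational map has a Poincar\'e extension if and only if it has no recurrent critical point and at most one periodic Fatou component.
\end{theorem}

By theorems of Ma\~n\'e and Sullivan, the maps in Theorem \ref{thm:main} are those without recurrent critical points for which one of the following holds:
\begin{enumerate}[(A)]
\item the Julia set $J(R)$ is $\S^2$;
\item the Fatou set $F(R)$ is the basin of an attracting fixed point;
\item $F(R)$ is the basin of a parabolic fixed point with one petal.
\end{enumerate}
For example, every rational map whose critical points are strictly preperiodic extends. A map with $J(R)=\S^2$ extends exactly when it is semi-hyperbolic in the sense of Carleson, Jones and Yoccoz \cite{CJY94}, a condition which Lyubich and Minsky \cite{LM97} identified as the analogue of convex cocompactness. The basin in (B) and (C) need not be connected, so there are open sets of extendable maps besides the component found in \cite{Mar04}.

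The boundary map also determines the type of the Denjoy-Wolff point. Following \cite{Fle26}, a map whose orbits tend to the boundary is of {\it zero-step} type if the hyperbolic distance between consecutive points of an orbit tends to zero, and of {\it positive-step} type otherwise.

\begin{theorem}
\label{thm:dw}
Let $f$ be a Poincar\'e extension of $R$, with Denjoy-Wolff point $w$. If $J(R)=\S^2$, then $w\in\B^3$. Otherwise $w$ is the attracting or parabolic fixed point of $R$, and $f$ is of positive-step type. In particular, no Blaschke product of $\B^3$ is of zero-step type.
\end{theorem}

This contrasts with the disk, where zero-step Blaschke products are plentiful. It answers \cite[Section 10, Question 3]{Fle26} for proper maps of $\B^3$. Without properness the answer is the opposite, see the remark at the end of Section 4. Our construction also gives new Julia sets in all dimensions.

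\begin{corollary}
\label{cor:julia}
Let $R$ satisfy the conditions of Theorem \ref{thm:main}, with $J(R)\neq\S^2$. For every $n\geq3$, $R$ extends to a uniformly quasiregular map of $\S^n\supset\S^2$ whose Julia set is $J(R)$. In particular, there is a Sierpi\'nski carpet which is a Julia set in every dimension.
\end{corollary}

In higher dimensions the same obstruction leads to rigidity.

\begin{theorem}[Rigidity]
\label{thm:rigid}
Let $n\geq4$ and let $f$ be a Blaschke product of $\B^n$ with a fixed point in $\B^n$. Then its boundary map is a Latt\`es map of $\S^{n-1}$.
\end{theorem}

Fletcher and Macclure \cite{FM20} classified the behaviour of a uniformly quasiregular map on a Julia set which is a quasisphere, assuming that every Julia point is conical. We show that for the maps of Theorem \ref{thm:rigid} this assumption is automatic, and then apply a theorem of Martin and Mayer \cite{MM03}.

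The proof of necessity in Theorem \ref{thm:main} has two ingredients. First, the height of an iterate above the boundary is a positive $\mathcal A$-harmonic function. This gives a doubling property for the boundary iterate on any disk where it omits a value. Second, the theorems of \cite{Fle26} show that high iterates expand a visual scale on the sphere. An induction combining the two removes the proviso about omitted values. The principle that doubling detects non-recurrence is familiar from \cite{CJY94} and from Rivera-Letelier's work on the measure of maximal entropy \cite{RL10}.

For sufficiency, we start with an extension which is asymptotically conformal at the sphere, away from the critical points. We then compose it with a flow towards the intended Denjoy-Wolff point, fast enough that the shadow of the image of a point contains the image of its shadow. This bounds the distortion along every orbit by a convergent sum. It may be viewed as an asymptotic version of the conformal trap method of \cite{IM96}.

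Section 2 contains background material. In Section 3 we prove the doubling property, and in Section 4 the strict Schwarz-Pick Lemma and Theorem \ref{thm:dw}. Section 5 completes the proof of necessity and proves Theorem \ref{thm:rigid}. The construction, and the proof of Corollary \ref{cor:julia}, are in Section 6. We end with some open questions.

\section{Preliminaries}

\subsection{Notation}

We write $\rho$ for the hyperbolic metric of $\B^n$, $B(x,r)$ for Euclidean balls, and $a\asymp b$ if $a/b$ is bounded above and below by positive constants. The sphere $\S^{n-1}$ carries the chordal metric. For $z\in\S^{n-1}$ and $0<r\leq1$ we put
\[ D(z,r)=B(z,r)\cap\S^{n-1},\qquad p(z,r)=(1-r)z .\]
If $\rho(y,y')$ is bounded, then $|y-y'|=O(1-|y|)$, $1-|y|\asymp1-|y'|$, and $|y-\zeta|\asymp|y'-\zeta|$ for all $\zeta\in\S^{n-1}$.

\subsection{Blaschke products}

Our reference for quasiregular maps is \cite{Ric93}. A map is uniformly $K$-quasiregular if all its iterates are $K$-quasiregular. A proper quasiregular self-map $f$ of $\B^n$ extends by reflection to a quasiregular map of $\S^n=\R^n\cup\{\infty\}$ with the same dilatation \cite[Section VII.3]{Ric93}. We denote the extension by $f$ too, and its restriction to $\S^{n-1}$ by $R$. Note that $f^{-1}(\S^{n-1})=\S^{n-1}$.

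If $n\geq3$ and $f$ is a Blaschke product, then $R$ has the same degree as $f$. It is uniformly quasiregular, by the metric definition of quasiregularity \cite[Section II.6]{Ric93}; see also \cite{FM20}. For $n=3$ it is therefore quasiconformally conjugate to a rational map \cite{Hin96}, and the conjugacy extends quasiconformally to $\B^3$.

\subsection{The chain metric}

We use the following statement, contained in \cite[Theorem 1.2, Lemma 6.2, Proposition 6.3 and Theorem 6.4]{Fle26}.

\begin{theorem}[Fletcher]
\label{thm:fletcher}
Let $f:\B^n\to\B^n$ be non-injective and uniformly quasiregular. There are a point $w\in\overline{\B^n}$, a metric $d$ on $\B^n$ and a constant $C$ such that:
\begin{enumerate}[(a)]
\item $f^k\to w$ locally uniformly on $\B^n$;
\item $d(f(x),f(y))\leq d(x,y)$ and $C^{-1}\rho\leq d\leq C\rho+C$;
\item if $0\leq t\leq d(x,y)$, there is $y'$ with $d(x,y')\leq t+C$ and $d(y',y)\leq d(x,y)-t+C$;
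\item for each $\epsilon>0$, the quantity $d(0,y)+d(0,y')-d(y,y')$ is bounded above on pairs with $|y-y'|\geq\epsilon$.
\end{enumerate}
\end{theorem}

Part (c) says that $d$ is roughly geodesic, and (d) holds because the Gromov boundary of $(\B^n,d)$ is $\S^{n-1}$. We call $\ell(x)=d(0,x)$ the {\it depth} of $x$. It tends to infinity exactly when $|x|\to1$.

\subsection{Rational maps}

For the basic theory see \cite{Mil06}. A {\it pullback} of length $k$ of a disk $D$ is a component of $R^{-k}(D)$.

\begin{theorem}[Ma\~n\'e \cite{Man93}]
\label{thm:mane}
Suppose $R$ has no recurrent critical point. Then it has no Cremer point, Siegel disk or Herman ring. Let $X\subset\S^2$ be compact and contain no attracting or parabolic periodic point. There is $N$ such that for all small $\epsilon>0$, every pullback of a disk $D(x,\epsilon)$, $x\in X$, is simply connected and is mapped with degree at most $N$. The diameters of these pullbacks tend to zero uniformly as $\epsilon\to0$, and also uniformly as the length tends to infinity.
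\end{theorem}

See \cite{ST00} and \cite{CJY94} for proofs when $x\in J(R)$. For $x\in F(R)$ the statement is elementary, since a small disk about $x$ has disjoint pullbacks and meets each critical orbit at most once.

If a parabolic fixed point with one petal is placed at infinity, we may normalize so that $R(z)=z+1+O(z^{-1})$ and $R'(z)=1+O(z^{-2})$. For $L$ large, $\Re z$ then increases by at least $1/2$ at each step of an orbit segment $(z_j)$ in $\{|z|\geq L\}$. Hence
\begin{equation}
\label{eq:cusp}
\sum_j|z_j|^{-2}=O(1/L).
\end{equation}
In particular, the iterates of $R$, and of its inverse branch fixing $\infty$, have derivative at most $2$ in modulus for as long as the orbit stays in this region.

\section{Doubling}

In Sections 3 to 5, $n\geq3$ and $f$ is a uniformly $K$-quasiregular Blaschke product of $\B^n$ with boundary map $R$, and $w$, $d$, $\ell$ are as in Theorem \ref{thm:fletcher}. When $n=3$ we assume that $R$ is rational.

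\begin{lemma}
\label{lem:compact}
Consider the $K$-quasiregular maps $g:B(0,2)\to\R^n$ which commute with reflection in $\{x_n=0\}$, map the upper half-ball into $\{x_n>0\}$, and satisfy $g(0)=0$ and $g_n(e_n)=1$. Every sequence of such maps has a subsequence converging locally uniformly on $B(0,3/2)$ to a non-constant quasiregular map into $\R^n$.
\end{lemma}

\begin{proof}
The last coordinate $g_n$ is $\mathcal A$-harmonic, with structure constants depending only on $n$ and $K$ \cite[Chapter 14]{HKM}. Harnack's inequality along a chain of balls gives $|g_n(x)|\leq C|x_n|^{-\beta}$ on $B(0,7/4)$, where $C,\beta>0$ depend only on $n$ and $K$. So $|g_n|^{1/(2\beta)}$ has bounded integral there. The local maximum estimate \cite[Theorem 3.34]{HKM} holds for every positive exponent, and so bounds $|g_n|$ on $B(0,3/2)$.

Thus the maps take values in a fixed slab, and form a normal family by \cite{Min82}. A limit is non-constant by the normalization. It is therefore open, and so it omits $\infty$.
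\end{proof}

\begin{definition}
A pair $(z,r)$ is {\rm $k$-regular} if $r\leq1/100$ and $\diam R^k(D(z,4r))\leq1$.
\end{definition}

\begin{lemma}
\label{lem:shadow}
There are $C,N,\kappa>0$, depending only on $n$ and $K$, with the following properties. Let $(z,r)$ be $k$-regular and put $\delta=\diam R^k(D(z,r))$. Then:
\begin{enumerate}[(a)]
\item $\rho\big(f^k(p(z,r)),\,p(R^k(z),\delta)\big)\leq C$;
\item if $n=3$, $R^k$ takes each value at most $N$ times in $D(z,r)$, counting multiplicity;
\item if $n=3$, there is $t\in[r/2,r]$ such that $|R^k-R^k(z)|\geq\kappa\delta$ on $\partial D(z,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Map the source ball to the upper half-space by a M\"obius map sending $z$, $-z$, $p(z,r)$ to $0$, $\infty$, $e_n$. Then $D(z,r)$ becomes a disk of radius between $0.9$ and $1.1$, and $D(z,4r)$ contains the disk of radius $2$. Do the same in the target, sending $R^k(z)$ to $0$ and its antipode to $\infty$, and scaling so that $f^k(p(z,r))$ has last coordinate $1$.

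In these coordinates $f^k$ becomes a map $g$ whose poles lie on $\{x_n=0\}$. By regularity it has no poles in $B(0,2)$, so Lemma \ref{lem:compact} applies. Non-constant quasiregular maps are discrete. By compactness, therefore, the image of $D(z,r)$ has diameter $\asymp1$ in the target coordinates, and $g(e_n)$ is at bounded hyperbolic distance from $e_n$. The target coordinates are bi-Lipschitz up to scale on $D(R^k(z),1)$, so (a) follows.

For $n=3$ the limits are non-constant holomorphic functions on the disk of radius $3/2$. Hence (b) and (c) follow from compactness and Hurwitz's Theorem.
\end{proof}

\section{A strict Schwarz-Pick Lemma and the Denjoy-Wolff point}

Away from $w$, high iterates do not merely fail to increase depth but decrease it by a definite amount.

\begin{lemma}[Strict Schwarz-Pick Lemma]
\label{lem:strict}
For all $\epsilon,M>0$ there is $m$ such that, if $k\geq m$ and $|f^k(p)-w|\geq\epsilon$, then
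\[ \ell(f^k(p))\leq\ell(p)-M .\]
\end{lemma}

\begin{proof}
Let $C$ be as in Theorem \ref{thm:fletcher}, let $C'$ be the bound in part (d) for $\epsilon/2$, and put $t=M+C+C'$. Choose $m$ so that $f^k$ maps $\{\ell\leq t+C\}$ into $B(w,\epsilon/2)$ for all $k\geq m$. Then $\ell(p)>t$, so there is $y$ with $\ell(y)\leq t+C$ and $d(y,p)\leq\ell(p)-t+C$. Since $|f^k(y)-f^k(p)|\geq\epsilon/2$,
\[ \ell(f^k(p))\leq d(f^k(y),f^k(p))+C'\leq d(y,p)+C'\leq\ell(p)-M. \qedhere\]
\end{proof}

\begin{proposition}
\label{prop:type}
Let $n=3$. If $F(R)=\emptyset$, then $w\in\B^3$. Otherwise $F(R)$ is the basin of $w$, which is either attracting and not critical, or parabolic with one petal. In particular, $R$ has at most one periodic Fatou component.
\end{proposition}

\begin{proof}
{\it Step 1: the case $F(R)\neq\emptyset$.} The set $\S^3\setminus J(R)$ is connected and invariant. The iterates of $f$ are normal on it by Miniowitz's version of Montel's Theorem \cite{Min82}. Each limit equals $w$ on $\B^3$, and hence everywhere. By symmetry $w\in\S^2$. So all of $F(R)$ converges to $w$, which is thus an attracting or parabolic fixed point. If $w$ were critical, $R^k$ would have multiplicity at least $2^k$ at $w$, contrary to Lemma \ref{lem:shadow}(b).

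Suppose $w$ is parabolic with $q\geq2$ petals, all fixed by $R^l$. Take small disks $D(z_1,r)$, $D(z_2,r)$ in two different attracting petals. Their images under $R^{lk}$ are at distance $\asymp k^{-1/q}$ from each other and have diameter $o(k^{-1/q})$. By Lemma \ref{lem:shadow}(a), the hyperbolic distance between $f^{lk}(p(z_1,r))$ and $f^{lk}(p(z_2,r))$ tends to infinity. This contradicts Theorem \ref{thm:fletcher}(b).

For the rest of the proof, suppose that $F(R)=\emptyset$ and $w\in\S^2$. Then $w$ is a repelling or Cremer fixed point of $R$.

{\it Step 2: $w$ is not repelling.} Suppose it has multiplier $\lambda$ with $|\lambda|>1$. Fix $l$. For $y=p(z,r)$ close enough to $w$, Lemma \ref{lem:shadow}(a) gives $|f^l(y)-w|\asymp|\lambda|^l|y-w|$, with constants independent of $l$. For large $l$ this prevents $f^{lk}(0)$ from converging to $w$.

{\it Step 3: $w$ is not a Cremer point.} Suppose it is. By P\'erez-Marco \cite{PM97}, there is a small non-degenerate full continuum $\mathcal K\ni w$ with $R(\mathcal K)=\mathcal K$ and the following property. If $\varphi$ maps the exterior of the unit disk conformally onto $\S^2\setminus\mathcal K$, then $g=\varphi^{-1}\circ R\circ\varphi$ extends to an analytic diffeomorphism of the unit circle with irrational rotation number. Choose $x$ on the circle at which $\varphi$ has a radial limit different from $w$.

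Let $q$ be a large denominator of a convergent of the rotation number, and put $a=|g^q(x)-x|$. Denjoy's estimates \cite[Chapter I]{dMvS} give $|(g^q)'(x)|\asymp1$. They also give $\sum_{j<q}|(g^j)'(x)|\leq C/a$, because the first $q$ images of the arc from $x$ to $g^q(x)$ are disjoint and have bounded distortion. Sum the nonlinearity of $g$ along the orbit. By induction on $j\leq q$, we find $c>0$ independent of $q$ such that $g^j$ is defined on $\{|\xi-x|<ca\}$, with $|(g^j)'(\xi)/(g^j)'(x)-1|\leq1/10$ there.

Put $\xi=(1+ca/2)x$. Then $|(g^q)'|\asymp1$ near $\xi$, and $g^q$ moves $\xi$ a bounded distance in the hyperbolic metric of the exterior disk. Let $z=\varphi(\xi)$ and let $r$ be a small fixed multiple of $\dist(z,\mathcal K)$. By Koebe's Theorem, $(z,r)$ is $q$-regular, $\diam R^q(D(z,r))\asymp r$ and $|R^q(z)-z|=O(r)$. By Lemma \ref{lem:shadow}(a), $f^q$ moves $p(z,r)$ a bounded hyperbolic distance. As $q\to\infty$, both $p(z,r)$ and its image tend to the chosen radial limit, which is not $w$. This contradicts Lemma \ref{lem:strict}.
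\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dw}]
Only the step type remains. Let $D=D(z,r)$ be a small disk in $F(R)$ and $p=p(z,r)$. For fixed $m$ and $k\to\infty$, compare $R^k(D)$ with $R^{k+m}(D)$. In the attracting case, the ratio of their diameters is exponentially large in $m$. In the parabolic case, they have diameter $\asymp k^{-2}$ and their marked points $R^k(z)$, $R^{k+m}(z)$ are at distance $\asymp mk^{-2}$. In both cases Lemma \ref{lem:shadow}(a) gives
\[ \lim_{m\to\infty}\liminf_{k\to\infty}\rho(f^k(p),f^{k+m}(p))=\infty .\]
Any two orbits stay a bounded hyperbolic distance apart, so no orbit has steps tending to zero. Finally, the zero-step property is invariant under quasiconformal conjugacy.
\end{proof}

We remark that properness is needed here. By \cite[Proposition 9.2]{Fle26}, there is a non-injective quasiregular map $f_0:\Hp^n\to\{x_n>1\}$ with $f_0(x)=2x$ for $x_n\geq1$. The map $f_0/2+e_n$ sends $\Hp^n$ into $\{x_n>1\}$, where it is the translation by $e_n$. It is therefore non-injective, uniformly quasiregular and of zero-step type, in every dimension.

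\section{Non-recurrence and rigidity}

Lemma \ref{lem:shadow} says nothing about pairs which are not regular. The next result shows that regularity can be detected from the orbit of the single point $p(z,r)$.

\begin{proposition}
\label{prop:regular}
Suppose that $w\in\B^n$ or that $n=3$. For every small $\epsilon>0$ there is $T$ such that, if $p=p(z,r)$ and $k\geq0$ satisfy
\[ |f^k(p)-w|\geq\epsilon\quad\text{and}\quad\ell(f^k(p))\geq T,\]
then $(z,r)$ is $k$-regular.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:type}, $w$ is an interior point, an attracting fixed point of $R$, or a parabolic fixed point with one petal. Let $M$ bound $d(p(z,r),p(z,16r))$ for all $z$ and all $r\leq1/16$, and take $m\geq1$ from Lemma \ref{lem:strict}. In the first two cases $f^k\to w$ uniformly near $w$, so we may assume that $f^m$ maps $\B^n\cap B(w,2\epsilon)$ into $B(w,\epsilon)$.

Call a quantity {\it tiny} if it has a bound, independent of $p$ and $k$, which tends to $0$ as $T\to\infty$. We argue by induction on $k$, with $T$ large. If $k\leq m$, then $\ell(p)\geq T-\ell(f^k(0))$. So $r$ is tiny, and the claim follows from uniform continuity.

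Let $k>m$. Then $r$ is tiny by Lemma \ref{lem:strict}. Let $j$ be the largest integer in $[1,k-m]$ with $|f^j(p)-w|\geq2\epsilon$, or $j=0$ if there is none.

{\it Step 1: $R^j(D(z,16r))$ has tiny diameter.} This is clear if $j=0$. Otherwise put $p'=p(z,16r)$. Lemma \ref{lem:strict} gives $\ell(f^j(p))\geq T+M$, and $d(f^j(p),f^j(p'))\leq M$. Hence $\ell(f^j(p'))\geq T$ and $|f^j(p')-f^j(p)|$ is tiny, so $|f^j(p')-w|\geq\epsilon$. By induction $(z,16r)$ is $j$-regular. Lemma \ref{lem:shadow}(a) shows that the diameter in question is $\asymp1-|f^j(p')|$, which is tiny.

If $j=k-m$, the uniform continuity of $R^m$ completes the induction. By the choice of $m$, this always happens unless $w$ is parabolic. So assume that $w$ is parabolic and $j<k-m$. Put
\[ y=f^{j+1}(p)=p(\zeta,t),\qquad y^*=f^{k-m}(p).\]
The orbit from $y$ to $y^*$ lies in $B(w,2\epsilon)$.

{\it Step 2: $t/|\zeta-w|^2$ is tiny.} We have $\ell(y^*)\geq T$. Also $|y^*-w|$ is bounded below, since $f^m$ is continuous at $w$ and $|f^m(y^*)-w|\geq\epsilon$. As $R$ has no other fixed point near $w$, it follows that $|f(y^*)-y^*|$ is bounded below for large $T$. Hence
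\[ d(y,f(y))\geq d(y^*,f(y^*))\to\infty\quad\text{as }T\to\infty .\]
By Lemma \ref{lem:shadow}(a), $f(y)$ is at bounded hyperbolic distance from $p(R(\zeta),t)$. So $t/|R(\zeta)-\zeta|$ is tiny, and $|R(\zeta)-\zeta|=O(|\zeta-w|^2)$ gives the claim.

{\it Step 3: passing the parabolic point.} By Step 1, $(z,4r)$ is $(j+1)$-regular. The point $f^{j+1}(p(z,4r))$ is at bounded hyperbolic distance from $y$. So Lemma \ref{lem:shadow}(a) shows that $R^{j+1}(D(z,4r))$ lies in a disk $E=D(\zeta,Ct)$. By Step 2, $E$ has tiny Euclidean diameter in the coordinate with $w=\infty$.

We claim that $R^i(E)$ has tiny diameter and lies in $D(w,3\epsilon)$ for $0\leq i\leq k-m-j-1$. This holds for $i=0$. If it holds for all indices less than $i$, then $R^i(E)$ has tiny diameter by \eqref{eq:cusp}. So $(z,r)$ is $(j+1+i)$-regular, and by Lemma \ref{lem:shadow}(a), $R^i(E)$ is at a tiny distance from $f^i(y)\in B(w,2\epsilon)$. This proves the claim. In particular $R^{k-m}(D(z,4r))$ has tiny diameter, and we finish as before.
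\end{proof}

\begin{lemma}
\label{lem:select}
Under the same hypothesis, for every small $\epsilon>0$ there are $\delta_0>0$ and $k_0$ with the following property. If $k\geq k_0$ and $|R^k(z)-w|\geq2\epsilon$, then there is $r=r(z,k)$ such that $(z,r)$ is $k$-regular and $\diam R^k(D(z,r))\geq\delta_0$. Moreover $r(z,k)\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Take $T$ from Proposition \ref{prop:regular}. Choose $\epsilon_1<\epsilon$ so that $\ell\geq T$ within distance $\epsilon_1$ of the sphere, and $k_0$ so that $|f^k(0)-w|<\epsilon$ for $k\geq k_0$. As $r$ increases from $0$ to $1$, the point $f^k(p(z,r))$ moves from $R^k(z)$ to $f^k(0)$. So there is $r$ with $|f^k(p(z,r))-R^k(z)|=\epsilon_1$.

By Proposition \ref{prop:regular}, $(z,r)$ is $k$-regular. By Lemma \ref{lem:shadow}(a), $\diam R^k(D(z,r))\asymp\epsilon_1$. The last assertion follows from Lemma \ref{lem:strict}.
\end{proof}

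\begin{proof}[Proof of necessity in Theorem \ref{thm:main}]
By Proposition \ref{prop:type}, there is at most one periodic Fatou component, and a recurrent critical point $c$ would lie in $J(R)\setminus\{w\}$. Suppose there is one. Apply Lemma \ref{lem:select} with $2\epsilon\leq|c-w|$, and put $D=D(c,\kappa\delta_0)$.

A pullback of $D$ of length $k\geq k_0$ contains a point $z$ with $R^k(z)=c$. By Lemma \ref{lem:shadow}(c) it lies in $D(z,r(z,k))$. By Lemma \ref{lem:shadow}(b) it is mapped with degree at most $N$. So the degrees of all pullbacks of $D$ are bounded.

On the other hand, put $W_0=D$. Given a pullback $W_i\ni c$, recurrence provides $k\geq1$ with $R^k(c)\in W_i$. Let $W_{i+1}$ be the component of $R^{-k}(W_i)$ containing $c$. Then $W_i$ is mapped onto $D$ with degree at least $2^i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The fixed point must be $w$. For small $\epsilon$, Lemma \ref{lem:select} therefore applies to every $z\in\S^{n-1}$ and all large $k$. By Lemma \ref{lem:compact}, the maps $\xi\mapsto R^k(z+r(z,k)\xi)$, written in a chart at $z$, have a subsequence converging near $0$ to a non-constant map. That is, every point of $\S^{n-1}$ is a {\it conical point} of $R$. Martin and Mayer \cite{MM03} proved that a uniformly quasiregular map of a sphere of dimension at least three whose conical points have positive measure is of Latt\`es type.
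\end{proof}

\section{Construction of the extension}

Now let $R$ be a rational map without recurrent critical points, of type (A), (B) or (C). In case (A) put $w=0\in\B^3$. Otherwise let $w\in\S^2$ be the non-repelling fixed point, which is not critical.

We use coordinates $x=(z,h)$ adapted to $w$. In case (A) they are defined by $x=e^{-h}z$. In cases (B) and (C) they are upper half-space coordinates with $w=\infty$, and $\|x\|$ denotes the norm in these coordinates. We normalize so that
\[ R(z)=\gamma(z)+O(1/z),\qquad\gamma(z)=\lambda z+b,\]
where $|\lambda|>1$ in case (B) and $\lambda=b=1$ in case (C).

We call $h$ the {\it height} of $x$. The {\it shadow} $\Delta(x)=\Delta(z,h)$ is the disk with centre $z$ and radius $h$, spherical in case (A) and Euclidean otherwise. Moving towards $w$ along a geodesic fixes $z$ and enlarges the shadow.

Let $Z\subset\S^2$ be the finite set of critical points and preimages of $w$ other than $w$. In the ball model, define
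\[ s(x)=\frac{(1-|x|)\,|x-w|}{\dist(x,Z)} .\]
This function is bounded, and $\log s$ is Lipschitz in the hyperbolic metric, except near $w$ in case (A). Near $w$ we have $s\asymp|x|$ in case (A), and $s\asymp h/\|x\|^3$ otherwise. Our extension will have pointwise dilatation $e^{O(s)}$, so we must bound sums of $s$ along orbits. For $W\subset\S^2$ put
\[ \sigma(W)=\min\{1,\diam W/\dist(W,Z)\}.\]
Then $\sigma$ increases with $W$, and $s(x)\leq C\sigma(\Delta(x))$ when $h\leq1$.

\begin{lemma}
\label{lem:sum}
Let $X=\S^2$ in case (A), and otherwise let $X=\{|z|\leq L\}$ with $L$ large. There are $\epsilon,S>0$ such that, if $W_0=D(x_0,\epsilon)$ with $x_0\in X$ and each $W_{j+1}$ is a component of $R^{-1}(W_j)$, then $\sum_j\sigma(W_j)\leq S$.
\end{lemma}

\begin{proof}
Take $\epsilon$ small, and $N$ as in Theorem \ref{thm:mane}. Choose a backward orbit $x_j\in W_j$, and let $W_j(r)$ be the pullback of $D(x_0,r)$ of length $j$ containing $x_j$. Fix $k$, and let $S(r)\leq k$ be the supremum of $\sum_{j<k}\sigma(W_j(r))$ over all $x_0\in X$ and all backward orbits. We bound $S(\epsilon)$ independently of $k$.

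Since $w\notin W_0$ and degrees are at most $N$, at most $N$ of the sets $W_j$ meet $Z$. By Koebe's Theorem for maps of bounded degree \cite[Section 2]{CJY94}, there is $\theta\in(0,1)$ such that
\[ \diam W_j(\theta\epsilon)\leq\tfrac12\dist(W_j(\theta\epsilon),\partial W_j).\]
So $\sigma(W_j(\theta\epsilon))\leq\frac12\sigma(W_j)$ whenever $W_j\cap Z=\emptyset$. Thus
\[ S(\theta\epsilon)\leq N+\tfrac12S(\epsilon).\]

Next, choose $m$ so that pullbacks of length at least $m$ have diameter less than $\theta\epsilon$. Let $i\leq\infty$ be the first index with $i\geq m$ and $x_i\in X$. Since $W_i\subset D(x_i,\theta\epsilon)$, the terms with $j\geq i$ contribute at most $S(\theta\epsilon)$.

In cases (A) and (B) we have $R^{-1}(X)\subset X$, so $i=m$. In case (C), the indices $m\leq j<i$ belong to one excursion outside $X$, along the inverse branch fixing $\infty$. The excursion begins in $\{|z|\leq L+2\}$ with a set of small diameter. By \eqref{eq:cusp}, its sets have Euclidean diameter at most $1$. So $\sigma(W_j)=O(|x_j|^{-2})$ along it, and these terms have bounded sum.

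Altogether $S(\epsilon)\leq m+C+N+\frac12S(\epsilon)$, and the lemma follows.
\end{proof}

We next build a first extension, whose iterates need not have bounded dilatation.

\begin{lemma}
\label{lem:first}
There are a quasiregular map $\Phi:\B^3\to\B^3$ with boundary values $R$, and constants $C_1>0$ and $h_0\in(0,1)$, such that:
\begin{enumerate}[(a)]
\item the singular values of $D\Phi(x)$, measured in the hyperbolic metric, lie between $e^{-C_1s(x)}$ and $e^{C_1s(x)}$ almost everywhere;
\item if $x=(z,h)$ and $\Phi(x)$ both have height at most $h_0$, then
\[ \Delta(\Phi(x))\supset R\big(\Delta(z,e^{-C_1s(x)}h)\big);\]
\item in case (A), $\Phi$ is the identity near $w$. Otherwise, as $\|x\|\to\infty$,
\[ \Phi(z,h)=\big(\gamma(z)+O(\|x\|^{-1}),\ h(|\lambda|+O(\|x\|^{-2}))\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: a radial extension.} Write $x=e^{-t}u$ with $u\in\S^2$. The hyperbolic metric is then $(du^2+dt^2)/\sinh^2t$. Let $l_c$ be the local degree of $R$ at a critical point $c$. The norm of $DR$ in the spherical metric equals $a(u)\prod_c|u-c|^{l_c-1}$, where $a$ is smooth and positive. For $0<t\leq1$ put
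\[ \omega(u,t)=\prod_c(|u-c|+t)^{l_c-1},\qquad\Lambda(u,t)=t\,a(u)\,\omega(u,t).\]
Choose conformal charts at each $c$ and $R(c)$ in which $R(\zeta)=\zeta^{l_c}$. For a small $\eta>0$, let $R_t$ be the winding map
\[ R_t(\zeta)=(\eta t/|\zeta|)^{l_c-1}\zeta^{l_c}\quad\text{on }\{|\zeta|\leq\eta t\},\]
and let $R_t=R$ outside these disks. For $t\geq1$ put $R_t=R_1$, $\omega(u,t)=\omega(u,1)$ and $\Lambda(u,t)=\Lambda(u,1)+t-1$. Define
\[ \Phi_0(u,t)=(R_t(u),\Lambda(u,t)),\qquad\Phi_0(0)=0.\]

With constants independent of $\eta$, we have
\[ \partial_t\Lambda\asymp\omega,\qquad|\nabla_u\Lambda|\leq C\omega,\qquad|(D_uR_t)^{-1}\partial_tR_t|\leq C\eta .\]
Fix $\eta$ so small that the Jacobian of $\Phi_0$ in these coordinates is at least $\frac12\partial_t\Lambda\det D_uR_t$, and that
\begin{equation}
\label{eq:shift}
|R_t(u)-R(u)|\leq\Lambda(u,t)/10 .
\end{equation}
The singular values of $D_uR_t$ are $\asymp\omega$, and $\omega\asymp\sinh\Lambda/\sinh t$. So $\Phi_0$ is quasiregular, with hyperbolic singular values $\asymp1$. If $\delta$ is the distance from $u$ to the critical points and $t/\delta$ is small, these singular values are $1+O(t/\delta)$.

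{\it Step 2: correction near $w$.} In case (A), choose a point near which $\Phi_0$ is a smooth diffeomorphism. Compose $\Phi_0$ on both sides with compactly supported diffeomorphisms of the ball, so that this point is moved to $0$ and the resulting map $\Phi$ is the identity near $0$.

In cases (B) and (C), let $\chi$ be a smooth cut-off function, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty]$. With $\chi=\chi(h/|z|)$, put
\[ \Phi_\infty(z,h)=\big(\gamma(z)+\chi\cdot(R(z)-\gamma(z)),\ h(|\lambda|+\chi\cdot(|R'(z)|-|\lambda|))\big)\]
for large $\|x\|$. This map satisfies (c), and its hyperbolic singular values are $1+O(h/\|x\|^3)$.

Let $\hat\gamma(z,h)=(\gamma(z),|\lambda|h)$. In the ball model $\Phi_0$ is smooth up to the boundary near $w$, with a conformal differential there. Hence both $\Phi_0$ and $\Phi_\infty$ equal $\hat\gamma+O(1)$, with derivative $D\hat\gamma+O(1/\|x\|)$. They also agree to first order along $\{h=0\}$. For a large constant $r$, let $\Phi=\Phi_0$ on $\{\|x\|\leq r\}$, and
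\[ \Phi=\chi(\|x\|/r)\,\Phi_0+(1-\chi(\|x\|/r))\,\Phi_\infty\]
elsewhere. On the shell $\{r\leq\|x\|\leq2r\}$ we have $D\Phi=D\hat\gamma+O(1/r)$, and $\Phi$ is smooth and conformal along the boundary. Thus (a) and (c) hold in all cases.

{\it Step 3: proof of (b).} Let $h\leq h_0$. In cases (B) and (C), if $|z|\geq2r$ then $\Phi(x)=(R(z),|R'(z)|h)$ and $h|R''/R'|=O(s)$ on $\Delta(x)$. So (b) holds there, and we may assume that $z$ stays away from $w$.

Consider a point at distance $t$ from the sphere and distance $\varrho\gg t$ from $w$. The points having the same radial and adapted coordinates, after matching the scales on the sphere, are at hyperbolic distance $O(t/\varrho)$ from each other. Fix a small $s_0>0$ and suppose that $s(x)\leq s_0$. Then $t/\varrho=O(s(x))$ both for $x$ and for $\Phi(x)$, because $Z$ contains the preimages of $w$ other than $w$. Therefore $\Phi(x)$ is within hyperbolic distance $O(s(x))$ of $(R(z),|R'(z)|h)$, the derivative being spherical in case (A). As $R$ has distortion $1+O(s(x))$ on $\Delta(x)$, (b) follows for large $C_1$.

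Finally, if $s(x)\geq s_0$, then $x$ lies within $O(h)$ of some $c\in Z$, of local degree $l\geq1$. If $R(c)=w$, the distances from $\Phi(x)$ to $w$ and to the sphere are both $\asymp h^l$. For small $h_0$ the height of $\Phi(x)$ then exceeds $h_0$, so this case does not occur. If $R(c)\neq w$, the height of $\Phi(x)$ is $\asymp h^l$. The change of coordinates contributes errors $O(h^{l+1})$, so by \eqref{eq:shift}, $R(z)$ lies in the concentric half of $\Delta(\Phi(x))$. Hence $\Delta(\Phi(x))\supset R(\Delta(z,c'h))$ for a constant $c'>0$. It remains to choose $C_1$ with $e^{-C_1s_0}\leq c'$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:main}]
{\it Step 1: choice of constants.} In case (A), let $V$ be a ball about $w$ on which $\Phi$ is the identity. Otherwise let $V=\{\|x\|\geq L\}$, with $L$ large enough for Lemma \ref{lem:sum} and for the following property.
\begin{itemize}
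\item[($*$)] If $y_0,y_1,\ldots$ is a finite or infinite sequence in $V$, and each $y_{j+1}$ lies vertically above $\Phi(y_j)$, then $\sum_js(y_j)$ is uniformly bounded. Moreover each $\Phi(y_j)$ has at least half the height of $y_0$.
\end{itemize}
This follows from Lemma \ref{lem:first}(c). Indeed, $\|y_j\|$ grows geometrically in case (B), and $\Re z$ grows by at least $1/2$ at each step in case (C). So $\sum_j\|y_j\|^{-2}=O(1/L)$.

Take $X$ and $\epsilon$ from Lemma \ref{lem:sum}. Choose $h_1\leq h_0$ so that $\Phi$ maps $\{h\geq h_0\}$ into $\{h\geq h_1\}$, and $\Delta(z,h_1)\subset D(z,\epsilon)$ for all $z$. This is possible by compactness and Lemma \ref{lem:first}(c).

{\it Step 2: the flow.} Let $\Psi$ be the time-$A$ map of the vector field which points towards $w$ along geodesics and has hyperbolic length $s$. It moves points a bounded hyperbolic distance, so it extends to the sphere as the identity. We choose $A$ so large that
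\begin{enumerate}[(i)]
\item $\Psi$ maps $\{h\geq h_1/2\}$ into $V$;
\item if $y=\Psi(x)$ has height $h\leq h_0$, then $x$ has height at most $e^{-C_1s(y)}h$.
\end{enumerate}
Condition (i) can be met because $\{h\geq h_1/2\}\setminus V$ is relatively compact. For (ii), the geodesic segment between the two heights in question has length $O(s(y))$, and the speed along it is $\asymp s(y)$. It is therefore traversed in bounded time.

The covariant derivative of the vector field is $O(s)$, except near $w$ in case (A), where it is a scalar plus $O(s)$. Also $s(\Psi(x))\asymp s(x)$, with constants depending on $A$. Define
\[ f=\Phi\circ\Psi .\]
Then $f$ is quasiregular, has boundary values $R$, and its dilatation at almost every $x$ is at most $e^{Cs(x)}$. By the chain rule, it suffices to bound $\sum_js(x_j)$ uniformly over all orbits $x_j=f^j(x_0)$.

{\it Step 3: the high part of an orbit.} Let $k\leq\infty$ be the first index at which $x_k$ has height at least $h_1$, and suppose that $k$ is finite. In case (A), (i) shows that the orbit enters $V$ at the next step. There $f=\Psi$, so $s(x_j)$ decays geometrically. In the other cases, (i) and ($*$) show inductively that $x_j$ has height at least $h_1/2$ and $\Psi(x_j)\in V$ for all $j\geq k$. In all cases $\sum_{j\geq k}s(x_j)$ is uniformly bounded.

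{\it Step 4: the low part of an orbit.} If $j+1<k$, then $\Psi(x_j)$ has height less than $h_0$, by the choice of $h_1$. So (ii) and Lemma \ref{lem:first}(b) give
\[ \Delta(x_{j+1})\supset R(\Delta(x_j)).\]
Write $x_j=(z_j,\cdot)$, and let $i<k$ be any index with $z_i\in X$. The shadows $\Delta(x_i),\Delta(x_{i-1}),\ldots,\Delta(x_0)$ lie in successive pullbacks of $D(z_i,\epsilon)$. By Lemma \ref{lem:sum},
\[ \sum_{j\leq i}s(x_j)\leq C\sum_{j\leq i}\sigma(\Delta(x_j))\leq CS .\]
The remaining indices $j<k$, if any, come after the last such $i$. For these $\Psi(x_j)\in V$, and their sum is bounded by ($*$). Thus $f$ is uniformly quasiregular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:julia}]
In cases (B) and (C), the proof above shows more: the hyperbolic singular values of $Df^k$ are bounded above and below, independently of $k$. For $n=3$ we extend $f$ by reflection. For $n\geq4$, the complement of $\S^2$ in $\S^n$ is conformally $\Hp^3\times\S^{n-3}$. We use $f\times\operatorname{id}$ there and $R$ on $\S^2$. This map is Lipschitz, and its iterates have uniformly bounded dilatation.

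The complement of $J(R)$ is invariant, so it lies in the Fatou set by \cite{Min82}. The iterates are not normal at points of $J(R)$, since their restrictions to $\S^2$ are not.

For the last assertion, take a hyperbolic map $z^2+\mu z^{-2}$ whose critical points all escape and whose Julia set is a Sierpi\'nski carpet \cite{DLU05}. Perturb it slightly so that its unique attracting fixed point is no longer critical. The perturbed map is of type (B), and its Julia set is still a carpet.
\end{proof}

\section{Open questions}

The results above leave the following unresolved.

\begin{enumerate}[1.]
\item Let $n\geq4$. Can a Blaschke product of $\B^n$ have Julia set $\S^{n-1}$ and its Denjoy-Wolff point on the boundary? Theorem \ref{thm:rigid} does not cover this case. For $n=3$ we excluded it using P\'erez-Marco's theorem, which is two-dimensional.
\item Which rational maps extend to uniformly quasiregular maps of $\S^3$ if the ball is not required to be invariant? Lemma \ref{lem:compact} is then unavailable. The Feigenbaum polynomial is a natural test case.
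\item Theorem \ref{thm:main} classifies boundary values, not the extensions themselves. What invariants distinguish two Poincar\'e extensions of the same rational map up to quasiconformal conjugacy near the Julia set?
\end{enumerate}

\end{document}
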